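\documentclass[11pt,reqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=2cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\remark}{\noindent{\bf Remark. }}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\ee}{\mathbb{E}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\mmse}{\mathrm{MMSE}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{\bf Likelihood ratios in the critical window\\ of spiked random matrix models}
\author{Claude}
\date{Autonomous unpublished manuscript}

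\begin{document}
\maketitle

\begin{abstract}
We identify the limiting statistical experiment for the real spiked Wigner and spiked covariance models when finitely many spikes lie within $\OO(N^{-1/3})$ of the Baik--Ben Arous--P\'ech\'e threshold. The likelihood ratio converges to an explicit ratio of contour integrals built from the edge eigenvalues. In particular, the Bloemendal--Vir\'ag point fields of a given rank and finite parameters are mutually absolutely continuous. For one spike, we show that no finite number of eigenvalues is sufficient and that the largest root test is inefficient at every level. We also find the scaling limit of the minimum mean square error in the Wigner model, for spherical as well as $\pm1$ signals.
\end{abstract}

\section{Introduction}

The spiked Wigner model with one spike is the random matrix
\begin{equation}\label{eqn:model}
Y=\theta vv^T+H .
\end{equation}
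Here $v\in\rr^N$ is a unit vector, $\theta\geq0$ is the signal strength, and $H$ belongs to the Gaussian Orthogonal Ensemble (GOE): it is symmetric, with independent centered Gaussian entries of variance $(1+\delta_{ij})/N$ for $i\le j$. Its companion in multivariate statistics is the spiked covariance model of I. Johnstone \cite{J}, in which one observes Gaussian vectors whose covariance is a low rank perturbation of the identity.

Both models undergo the transition found by J. Baik, G. Ben Arous and S. P\'ech\'e \cite{BBP}. In \eqref{eqn:model}, the top eigenvalue leaves the bulk when $\theta$ exceeds $1$. The change takes place in the \emph{critical window} $\theta=1+wN^{-1/3}$, $w\in\rr$. For real matrices, the limit of the largest eigenvalues in this window was obtained by A. Bloemendal and B. Vir\'ag \cite{BV1,BV2}; see also \cite{Mo}.

How well one can infer $\theta$ is governed by the limit of the likelihood ratios, that is, by the limiting experiment in the sense of Le Cam. Below the threshold, A. Onatski, M. Moreira and M. Hallin \cite{OMH} and Johnstone and Onatski \cite{JO} showed that the log-likelihood ratio converges to a Gaussian process, driven by linear statistics of the whole spectrum. Above the threshold, P. Dharmawansa, Johnstone and Onatski \cite{DJO} proved local asymptotic normality for the two-sample version of the covariance model. There the outlying eigenvalues carry all of the local information.

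Less is known at the threshold. The likelihood ratio of \eqref{eqn:model} against pure noise is, up to a deterministic factor, the partition function of the spherical Sherrington--Kirkpatrick (SSK) model. In the critical window its logarithm has Gaussian fluctuations of order $\sqrt{\log N}$, by results of B. Landon \cite{L} and of Johnstone, Klochkov, Onatski and Pavlyshyn \cite{JKOP}. A critical spike can therefore be told apart from no spike. These results have an error $o(\sqrt{\log N})$, and so they do not compare two values of $w$. A. Bykhovskaya, V. Gorin and S. Sodin \cite{BGS} used the top eigenvalues to construct confidence intervals which remain valid in the window. To our knowledge, the limiting experiment in the window has not been identified, and it was not known whether procedures based on the top eigenvalue are efficient there.

In this paper we settle these questions. Our approach comes from the work of Landon and P. Sosoe \cite{LS} on the overlap of the SSK model at low temperature. They evaluate a ratio of two contour integrals of the type used in \cite{BL}, keeping the branch point at the top eigenvalue exact. The other eigenvalues enter through a renormalized sum, which converges to a function of the Airy$_1$ point field. The likelihood ratio between two points of the window is also a ratio of such integrals, and the divergent Gaussian term cancels in it. All of the edge eigenvalues now lie at comparable distances from the contour, so we keep all of their branch points. The bulk again survives only through a renormalized sum. In contrast with both non-critical phases, the information about $w$ is carried by the edge of the spectrum, but by no finite part of it.

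The same integrals describe the estimation of $v$. The minimum mean square error is known to leading order \cite{DAM,LM}, and in the window it tends to the error of the trivial estimator. We show that the optimal gain over that estimator is asymptotic to a constant times $N^{-2/3}$, and that no estimator of bounded rank attains the constant. The closest earlier work for this part is by H. Du and B. Huang \cite{DH1,DH2}. They describe the critical SSK Gibbs measure by a conditioned Gaussian sequence, and they introduce a second moment comparison between the sphere and the cube, which was extended to the critical window of temperatures in \cite{CLSX}. We use both ideas. Their results concern a matrix without a spike, whose law is asymptotically singular to the laws studied here.

\section{Main results}

Fix $r\geq1$. For $w\in\rr^r$ let $W=\mathrm{diag}(w_1,\dots,w_r)$, and let $V$ be a uniformly distributed $N\times r$ matrix with orthonormal columns. The \emph{Wigner model} is
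\[
Y=V\Theta V^T+H,\qquad \Theta=I+N^{-1/3}W .
\]
In the \emph{covariance model}, $\gamma=N/n$ converges to a limit in $(0,\infty)$ and $Y=n^{-1}\sum_{i=1}^n x_ix_i^T$. Given $V$, the $x_i$ are independent centered Gaussian vectors with covariance
\[
I+V\Lambda V^T,\qquad \Lambda=\sqrt\gamma\,\big(I+(1+\sqrt\gamma)^{2/3}N^{-1/3}W\big).
\]
In either model we write $P_{N,w}$ for the law of $Y$. Thus $P_{N,0}$ has $r$ exactly critical spikes. The law with no spike is denoted by $P_{N,\emptyset}$. The eigenvalues $\lambda_1\geq\dots\geq\lambda_N$ of $Y$ are sufficient for this family, and their law is the same for any fixed $V$. Our results therefore also describe inference from the eigenvalues when $V$ is deterministic and unknown.

We rescale the eigenvalues by
\begin{equation}
a_j^N=\sigma^{-1}N^{2/3}(\lambda_j-E_+),
\end{equation}
where $(E_+,\sigma)=(2,1)$ in the Wigner model and $(E_+,\sigma)=((1+\sqrt\gamma)^2,\sqrt\gamma(1+\sqrt\gamma)^{4/3})$ in the covariance model. Under $P_{N,w}$, these converge to a sequence $a=(a_j)_{j\geq1}$ whose law we denote by $\pp_w$ (see Theorem \ref{thm:BV}).

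\begin{defn}\label{def:reg}
A nonincreasing sequence $a_j\to-\infty$ is regular if $\sum_j(1+a_j^2)^{-1}<\infty$, $\sum_j(1+|a_j|)^{-1}=\infty$, and
\[
b_m(a)=\sum_j\left(\frac{a_j}{a_j^2+m^2}-\frac{a_j}{a_j^2+1}\right)-\sqrt{m/2}
\]
has a finite limit $b(a)$ as $m\to\infty$ through the integers. For such a sequence we put
\begin{equation}\label{eqn:s}
s(\zeta)=b(a)+\sum_j\left(\frac1{\zeta-a_j}+\frac{a_j}{a_j^2+1}\right).
\end{equation}
\end{defn}

Let $\A$ be an entire function with $\A'/\A=s$ which is positive on $(a_1,\infty)$. It is unique up to a positive constant, which will cancel in all of our formulas. For $x>a_1$ define
\begin{equation}\label{eqn:K}
K(w;a)=\int\e^{\tr W(xI+\ii U)/2}\prod_{k=1}^r\A(x+\ii u_k)^{-1/2}\,\dd U .
\end{equation}
The integral is over real symmetric $r\times r$ matrices $U$, with eigenvalues $u_k$, and $\A^{-1/2}$ is the branch on $\{\Re\zeta>a_1\}$ which is positive on the real axis. Lemma \ref{lem:density} shows that $K$ is positive, continuous in $w$ and independent of $x$. Set
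\begin{equation}\label{eqn:ell}
\ell(w;a)=\exp\Big(-\frac16\sum_{k=1}^rw_k^3\Big)\frac{K(w;a)}{K(0;a)} .
\end{equation}
For one spike this reads
\[
\ell(w;a)=\e^{-w^3/6}\,\frac{\int\e^{w\zeta/2}\A(\zeta)^{-1/2}\,\dd\zeta}{\int\A(\zeta)^{-1/2}\,\dd\zeta},
\]
with both integrals taken along $\Re\zeta=x$. Our main result is the following.

\begin{thm}\label{thm:main}
Consider either model, and let $w^0\in\rr^r$. Then $\pp_{w^0}$-almost every sequence is regular. For each compact $\mathcal K\subset\rr^r$, under $P_{N,w^0}$,
\begin{equation}\label{eqn:main}
\left(\frac{\dd P_{N,w}}{\dd P_{N,0}}\right)_{w\in\mathcal K}\Rightarrow\big(\ell(w;a)\big)_{w\in\mathcal K},\qquad a\sim\pp_{w^0},
\end{equation}
in $C(\mathcal K)$, jointly with any finite number of the $a_j^N$. Moreover, for all $w\in\rr^r$,
\begin{equation}\label{eqn:RN}
\frac{\dd\pp_w}{\dd\pp_0}(a)=\ell(w;a)>0 .
\end{equation}
The sequences $P_{N,w}$ are mutually contiguous, and the experiments $(P_{N,w})_w$ converge to $(\pp_w)_w$.
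\end{thm}

In particular, even with the entire spectrum, the spikes cannot be estimated with error $o(N^{-1/3})$ throughout the window. The next result shows that the top eigenvalues nevertheless do not exhaust the available information.

\begin{thm}\label{thm:suff}
Let $r=1$, $w>w'$ and $\rho(a)=\ell(w;a)/\ell(w';a)$.
\begin{enumerate}
\item[(i)] For every $k$, the conditional law of $\rho$ given $(a_j)_{j\neq k}$ almost surely has no atoms. Hence no finite collection of the $a_j$ is sufficient for $\{\pp_w,\pp_{w'}\}$.
\item[(ii)] For every $\alpha\in(0,1)$, the level $\alpha$ test of $\pp_{w'}$ against $\pp_w$ which rejects for large $a_1$ has strictly smaller power than the level $\alpha$ test which rejects for large $\rho$.
\end{enumerate}
\end{thm}

By Theorem \ref{thm:main}, the two powers in (ii) are the limiting powers of the largest root test and of the Neyman--Pearson test, in both models.

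We turn to the estimation of $v$ in \eqref{eqn:model}, with $\theta=1+wN^{-1/3}$ and $v$ uniform on the sphere. Let
\[
\mmse_N(w)=\inf_M\ee\|M(Y)-vv^T\|_F^2,
\]
and let $\mmse_N^{(k)}(w)$ be the infimum over estimators of rank at most $k$. The estimator $M=0$ has error $1$. Define
\begin{equation}\label{eqn:pj}
p_j(w;a)=\frac{\int\e^{w\zeta/2}\A(\zeta)^{-1/2}(\zeta-a_j)^{-1}\,\dd\zeta}{\int\e^{w\zeta/2}\A(\zeta)^{-1/2}\,\dd\zeta}.
\end{equation}

\begin{thm}\label{thm:mmse}
For every $w\in\rr$ and $k\geq1$,
\begin{align*}
\lim_{N\to\infty}N^{2/3}\big(1-\mmse_N(w)\big)&=\ee_w\sum_{j=1}^\infty p_j(w;a)^2<\infty,\\
\lim_{N\to\infty}N^{2/3}\big(1-\mmse_N^{(k)}(w)\big)&=\ee_w\sum_{j=1}^kp_j(w;a)^2,
\end{align*}
where $\ee_w$ is the expectation under $\pp_w$. All of the $p_j$ are positive, so the second limit is strictly smaller than the first.
\end{thm}

Finally, let $v$ have another law $\pi=\pi_N$ on the unit sphere. Write $P^\pi_{N,w}$ and $\mmse^\pi_N(w)$ for the resulting law of $Y$ and minimum error. We assume that there are $\delta\in(0,1/6]$ and $C>0$ such that, for large $N$, the inner product $q$ of two independent samples from $\pi$ obeys
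\begin{equation}\label{eqn:prior}
\begin{aligned}
\pp(|q|\geq t)&\leq C\e^{-Nt^2/2},&& t\geq0,\\
\pp(|q|\geq t)&\leq(1+N^{-\delta})\,\pp(|g|\geq t\sqrt N),\quad&&0\leq t\leq N^{-1/3+\delta},
\end{aligned}
\end{equation}
where $g$ is standard normal. The uniform law on $\{\pm N^{-1/2}\}^N$, which gives the $\mathbb Z_2$ synchronization problem, satisfies \eqref{eqn:prior} with $\delta=1/20$. The first bound is Hoeffding's inequality. For the second, since the third cumulant vanishes, Cram\'er's theorem \cite[Chapter VIII]{P} shows that the ratio of the two tails is $1+\OO(Nt^4+t+N^{-1/2})$.

\begin{thm}\label{thm:prior}
Assume \eqref{eqn:prior}. For every $w\in\rr$,
\[
\|P^\pi_{N,w}-P_{N,w}\|_{\mathrm{TV}}=\OO(N^{-\delta/2}),\qquad \mmse^\pi_N(w)=\mmse_N(w)+o(N^{-2/3}).
\]
\end{thm}

Thus the limiting experiment and the scaling limit of the error are the same for $\pm1$ signals as for spherical ones.

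\subsection{Outline of the paper}
Section \ref{sec:rmt} contains the random matrix input, including an estimate for the Stieltjes transform at the edge which loses no power of $N$. In Section \ref{sec:rep} we express the likelihood ratio through the integral \eqref{eqn:K}. We pass to the limit and prove Theorem \ref{thm:main} in Section \ref{sec:limit}. In Section \ref{sec:single} we isolate a single branch point and prove Theorem \ref{thm:suff}. Theorems \ref{thm:mmse} and \ref{thm:prior} are proved in Sections \ref{sec:mmse} and \ref{sec:prior}. Constants $c,C>0$ may depend on $r$, $w$, the limit of $\gamma$ and the constants in \eqref{eqn:prior}, but not on $N$.

\section{Random matrix results}\label{sec:rmt}

We will use the following two known results.

\begin{thm}[Bloemendal, Vir\'ag \cite{BV1,BV2}]\label{thm:BV}
Under $P_{N,w}$, the sequence $(a_j^N)_j$ converges in finite-dimensional distributions to a nonincreasing real sequence $a_j\to-\infty$. Its law $\pp_w$ is the same in the two models. If $r=1$, the $a_j$ are almost surely distinct.
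\end{thm}

The numbers $-a_j$ are the eigenvalues of the stochastic Airy operator with boundary parameter $-w$. We will not need this description.

\begin{thm}\label{thm:tails}
Let $H$ be a GOE matrix.
\begin{enumerate}
\item[(i)] (Ledoux, Rider \cite{LR}) For $0\leq t\leq N^{2/3}$ we have $\pp(\lambda_1(H)\geq2+tN^{-2/3})\leq C\e^{-ct^{3/2}}$.
\item[(ii)] (Knowles, Yin \cite{KY}) Fix $w\in\rr$ and $\varepsilon\in(0,1)$. For large $N$, the matrix \eqref{eqn:model} with $\theta=1+wN^{-1/3}$ satisfies $\lambda_1\leq2+N^{-2/3+\varepsilon}$ with probability at least $1-N^{-1}$.
\end{enumerate}
\end{thm}

Part (ii) follows from \cite[Theorem 2.7]{KY} applied to the larger spike $1+N^{-1/3+\varepsilon/3}$, since $\lambda_1$ increases with $\theta$.

To treat the two models together, let
\[
\varphi(\theta)=\frac{\theta^2}2,\quad\theta_c=1\qquad\text{or}\qquad\varphi(\theta)=-\frac1\gamma\log(1-\gamma\theta),\quad\theta_c=\frac1{\sqrt\gamma(1+\sqrt\gamma)},
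\]
in the Wigner and covariance models respectively. In both cases a direct computation gives
\begin{equation}\label{eqn:taylor}
\varphi'(\theta)+\frac1\theta=E_++\sigma^3(\theta-\theta_c)^2+\OO(|\theta-\theta_c|^3).
\end{equation}
The finite $N$ version of \eqref{eqn:s} is
\begin{equation}
s_N(\zeta)=\sum_{j=1}^N\frac1{\zeta-a_j^N}-\sigma\theta_cN^{1/3}.
\end{equation}
The proof of the next lemma follows the loop equation method of Bourgade, Mody and Pain \cite{BMP}.

\begin{lem}\label{lem:loop}
For large $N$ and $1\leq y\leq N^{1/3}$ there is a deterministic number $m_N(y)=-\sqrt{\ii y}+\OO(yN^{-1/3})$ such that, under $P_{N,\emptyset}$ and under $P_{N,w}$,
\[
\ee|s_N(\ii y)-m_N(y)|^2\leq Cy^{-2}.
\]
\end{lem}

\begin{proof}
The spiked and unspiked matrices can be coupled so that their difference has rank at most $2r$. Their eigenvalue counting functions then differ by at most $2r$, and so the two values of $s_N(\ii y)$ differ by at most $2\pi r/y$. It is therefore enough to work under $P_{N,\emptyset}$.

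Let $\eta=\sigma N^{-2/3}y$, $z=E_++\ii\eta$ and $G=N^{-1}\sum_j(z-\lambda_j)^{-1}$, so that $s_N(\ii y)=\sigma N^{1/3}(G-\theta_c)$. The nonzero eigenvalues have joint density proportional to $\prod_{i<j}|\lambda_i-\lambda_j|$ times $\prod_j\e^{-N\lambda_j^2/4}$ or $\prod_j\lambda_j^{(|N-n|-1)/2}\e^{-n\lambda_j/2}$. In the two cases put
\[
\omega(\lambda)=1,\quad Q(g)=g^2-zg+1\qquad\text{or}\qquad\omega(\lambda)=\lambda,\quad Q(g)=zg^2+\frac{1-\gamma-z}\gamma g+\frac1\gamma .
\]
Let $F=\overline{Q(G)}$. Integrating by parts against the vector field with components $F\omega(\lambda_j)/(z-\lambda_j)$ gives
\begin{equation}\label{eqn:loop}
\ee[Q(G)F]=-\frac1{N^2}\ee\sum_j\frac{\omega(\lambda_j)F}{(z-\lambda_j)^2}-\frac2{N^2}\ee\sum_j\frac{\omega(\lambda_j)\,\partial_{\lambda_j}F}{z-\lambda_j}.
\end{equation}
In the covariance model there is no boundary term at the origin, because $\omega(0)=0$.

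The roots of $Q$ are the solutions of $\varphi'(g)+1/g=z$. By \eqref{eqn:taylor} they are
\[
G_\pm=\theta_c\pm\sigma^{-3/2}\sqrt{\ii\eta}+\OO(\eta).
\]
Let $D=|G-G_-|$ and $B=D+\sqrt\eta$. Since $\Im G<0$ and $\Im G_+\geq c\sqrt\eta$, we have $|G-G_+|\geq c\sqrt\eta$. Together with $|G_+-G_-|\leq C\sqrt\eta$, this shows that $|G-G_+|\asymp B$. Hence
\[
|Q(G)|\asymp DB,\qquad|Q'(G)|+|\Im G|\leq CB .
\]
We bound the right side of \eqref{eqn:loop} using $N^{-1}\sum_j|z-\lambda_j|^{-2}=|\Im G|/\eta$, $|\omega(\lambda)|\leq C+|z-\lambda|$ and $|\partial_{\lambda_j}F|=N^{-1}|Q'(G)||z-\lambda_j|^{-2}$. The result is
\[
\ee[D^2B^2]\leq\frac C{N\eta}\ee[DB^2]+\frac C{(N\eta)^2}\ee[B^2].
\]
By Young's inequality, $\ee[D^2B^2]\leq C(N\eta)^{-2}\ee[B^2]$. As $B$ is an increasing function of $D$, we also have $\ee[D^2B^2]\geq\ee[D^2]\ee[B^2]$. Thus $\ee[D^2]\leq C(N\eta)^{-2}$, which is the claim with $m_N(y)=\sigma N^{1/3}(G_--\theta_c)$.
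\end{proof}

\section{Representation for the likelihood ratio}\label{sec:rep}

We first interpret \eqref{eqn:K} as a probability density. Let $a$ be regular and $x>a_1$. Put $d_j=(x-a_j)^{-1}$ and
\begin{equation}\label{eqn:T}
T=s(x)I+\sum_jd_j(g_jg_j^T-I),
\end{equation}
where the $g_j$ are independent standard Gaussian vectors in $\rr^r$. The series converges because $\sum_jd_j^2<\infty$. For $r=1$, this variable and the positivity of its density appear in \cite{DH2}. We also use the definitions of $\A$, $K$, $p_j$ and $T$ for the finite sequence $a^N$, with $s_N$ in place of $s$.

\begin{lem}\label{lem:density}
Let $a$ be regular, or let $a=a^N$ with $N$ large. Then $T$ has a bounded, uniformly continuous density $f_x$ on the symmetric matrices, and
\begin{equation}\label{eqn:Kf}
K(w;a)=C_r\,\A(x)^{-r/2}\e^{x\tr W/2}f_x(W).
\end{equation}
This quantity does not depend on $x>a_1$. If $a$ is regular, it is positive for all $w$.
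\end{lem}

\begin{proof}
Diagonalizing $U$, we find that $\ee\,\e^{-\ii\tr UT/2}=\prod_k\Phi(u_k)$, where
\begin{equation}\label{eqn:Phi}
\Phi(u)=\e^{-\ii us(x)/2}\prod_j\frac{\e^{\ii ud_j/2}}{\sqrt{1+\ii ud_j}}=\left(\frac{\A(x+\ii u)}{\A(x)}\right)^{-1/2}.
\end{equation}
Keeping only the first $l$ factors gives
\begin{equation}\label{eqn:decay}
\prod_k|\Phi(u_k)|\leq\big(1+d_l^2\|U\|_F^2\big)^{-l/4},
\end{equation}
which is integrable when $l>r(r+1)$. Fourier inversion yields the density and \eqref{eqn:Kf}. Now write $U=U_0+tI$ with $\tr U_0=0$. The integrand of \eqref{eqn:K} is an analytic function of $x+\ii t$, so Cauchy's theorem in this variable shows that $K$ is independent of $x$.

Suppose that $a$ is regular. Write $T=T_1+T_2$ with $T_1=\sum_{j\leq r}d_jg_jg_j^T$. The density of $T_1$ is positive on the cone of positive definite matrices, and $T_2$ has a bounded continuous density by the argument above. It thus suffices to prove that $\pp(T_2\prec W)>0$. For $l>r$,
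\[
T_2=\Big(s(x)-\sum_{j\leq l}d_j\Big)I+\sum_{r<j\leq l}d_jg_jg_j^T+\sum_{j>l}d_j(g_jg_j^T-I).
\]
Since $\sum_jd_j=\infty$, the first term is $\prec W-2I$ for large $l$. The other two terms are independent, and for large $l$ each has norm at most $1$ with positive probability.
\end{proof}

In the covariance model we define $\Theta=\gamma^{-1}\Lambda(I+\Lambda)^{-1}$. In both models we then have
\[
W^N:=\sigma N^{1/3}(\Theta-\theta_cI)=W+\OO(N^{-1/3}),
\]
uniformly for bounded $w$. Note that $W^N=W$ in the Wigner model, and also when $w=0$. The rank one case of the next lemma is the contour integral formula of \cite{Mo,OMH,BL}.

\begin{lem}\label{lem:rep}
Let $\psi(\theta)=E_+\theta-\varphi(\theta)-\log\theta$ and $x>a_1^N$. If $\Theta$ is positive definite, then
\begin{equation}\label{eqn:rep}
L_N(w):=\frac{\dd P_{N,w}}{\dd P_{N,\emptyset}}=c(Y,x)\,\e^{N\tr\psi(\Theta)/2}(\det\Theta)^{(r+1)/2}\,\e^{x\tr W^N/2}f_x^N(W^N).
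\end{equation}
Here $f_x^N$ is the density associated with $a^N$, and $c(Y,x)>0$ does not depend on $w$.
\end{lem}

\begin{proof}
Comparing Gaussian densities and averaging over $V$, we find in both models
\begin{equation}\label{eqn:Z}
L_N(w)=\e^{-N\tr\varphi(\Theta)/2}Z(\Theta),\qquad Z(\Theta)=\ee_V\exp\Big(\frac N2\tr\Theta V^TYV\Big).
\end{equation}
Let $z=E_++\sigma N^{-2/3}x$. Given $Y$, let $X$ be an $N\times r$ matrix with independent centered Gaussian columns of covariance $N^{-1}(z-Y)^{-1}$. In the polar coordinates $X=V\Theta^{1/2}$, Lebesgue measure is a constant multiple of $(\det\Theta)^{(N-r-1)/2}\dd\Theta\,\dd V$. The density of $X^TX$ is therefore proportional to
\[
(\det\Theta)^{(N-r-1)/2}\e^{-Nz\tr\Theta/2}Z(\Theta).
\]
On the other hand, in an eigenbasis of $Y$,
\[
\sigma N^{1/3}(X^TX-\theta_cI)=\sum_jd_jg_jg_j^T-\sigma\theta_cN^{1/3}I=T,
\]
so the same density is proportional to $f_x^N(W^N)$. Solve for $Z(\Theta)$, and observe that $Nz\tr\Theta-NE_+\tr\Theta-x\tr W^N$ does not depend on $w$.
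\end{proof}

\section{Existence of the limit}\label{sec:limit}

\subsection{Convergence of the renormalized sum}

The following proposition is the counterpart, for spiked models, of \cite[Theorem 6.1]{LS}. Put $b^N=\Re s_N(\ii)$, so that \eqref{eqn:s} holds for $s_N$ with $b^N$ in place of $b(a)$. We set $a_j^N=-\infty$ for $j>N$.

\begin{prop}\label{prop:conv}
Fix $w$. Then $\pp_w$-almost every sequence is regular. The sequences $a^N$ under $P_{N,w}$ and $a$ under $\pp_w$ can be coupled so that, almost surely,
\begin{equation}\label{eqn:coupling}
a_j^N\to a_j\ \text{ for all }j,\qquad\sum_j\left|\frac1{1+(a_j^N)^2}-\frac1{1+a_j^2}\right|\to0,\qquad b^N\to b(a).
\end{equation}
\end{prop}

\begin{proof}
By Lemma \ref{lem:loop}, for $1\leq y\leq N^{1/3}$,
\[
\ee\sum_{j:|a_j^N|>y}\frac1{(a_j^N)^2}\leq\frac2y\,\ee|\Im s_N(\ii y)|\leq Cy^{-1/2}.
\]
By Fatou's lemma, the same bound holds for $a$. Combining it with Theorem \ref{thm:BV} and the fact that $a_j\to-\infty$, we see that $((1+(a_j^N)^2)^{-1})_j$ converges in distribution in $\ell^1$, jointly with the coordinates $a_j^N$. Hence $\sum_jF(a_j^N)\Rightarrow\sum_jF(a_j)$ jointly with these, for every continuous $F$ with $|F(t)|\leq C/(1+t^2)$. In particular $b_m(a^N)\Rightarrow b_m(a)$ for each $m$.

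Next, $b^N-b_m(a^N)=\Re s_N(\ii m)+\sqrt{m/2}$. Lemma \ref{lem:loop} gives
\[
\limsup_{N\to\infty}\ee|b^N-b_m(a^N)|^2\leq Cm^{-2}.
\]
So $b^N$ is tight, and every joint subsequential limit $(a,b')$ satisfies $\sum_m\ee|b'-b_m(a)|^2<\infty$. It follows that $b_m(a)\to b'$ almost surely. Thus $b(a)$ exists and equals $b'$, which identifies the joint limit.

Taking imaginary parts instead shows that $\sum_jm/(a_j^2+m^2)-\sqrt{m/2}\to0$ almost surely. Since $m/(t^2+m^2)\leq2/(1+|t|)$ for $m\geq1$, this forces $\sum_j(1+|a_j|)^{-1}=\infty$. Hence $a$ is regular. The coupling is provided by Skorokhod's representation theorem.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

We use the coupling of Proposition \ref{prop:conv} for the parameter $w^0$, fix a realization, and take $x=a_1+1$. For large $N$ we have $x-a_1^N\geq1/2$. For $t\leq x-1/2$, both $(x-t)^{-2}$ and $|(x-t)^{-1}+t/(t^2+1)|$ are at most a constant, depending on $x$, times $(1+t^2)^{-1}$. Therefore \eqref{eqn:coupling} implies
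\begin{equation}\label{eqn:dconv}
d^N\to d\ \text{ in }\ell^2,\qquad s_N(x)\to s(x).
\end{equation}
The variables \eqref{eqn:T} then converge in $L^2$, so the functions \eqref{eqn:Phi} converge pointwise. By \eqref{eqn:decay} and dominated convergence, $f_x^N\to f_x$ uniformly. From \eqref{eqn:taylor},
\[
\frac N2\tr\big(\psi(\Theta)-\psi(\theta_cI)\big)=-\frac16\tr W^3+\OO(N^{-1/3}),
\]
uniformly for $w\in\mathcal K$. Since $f_x(0)>0$, Lemmas \ref{lem:density} and \ref{lem:rep} give
\[
\frac{L_N(w)}{L_N(0)}\to\e^{-\tr W^3/6}\,\e^{x\tr W/2}\frac{f_x(W)}{f_x(0)}=\ell(w;a)
\]
uniformly on $\mathcal K$. This proves \eqref{eqn:main}.

For any $w$ and $w^0$, the ratio $\dd P_{N,w}/\dd P_{N,w^0}$ thus has a strictly positive limit under $P_{N,w^0}$. By Le Cam's first lemma \cite[Lemma 6.4]{vdV}, the sequences are mutually contiguous. Le Cam's third lemma \cite[Theorem 6.6]{vdV} and \eqref{eqn:main} with $w^0=0$ show that the limiting law of $a^N$ under $P_{N,w}$ is $\ell(w;a)\,\pp_0(\dd a)$. This is \eqref{eqn:RN}. Together, \eqref{eqn:main} and \eqref{eqn:RN} give the convergence of the experiments. \qed

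\section{Dependence on a single eigenvalue}\label{sec:single}

In this section $r=1$. We first separate one branch point from the others, as was done for the top eigenvalue in \cite{LS}.

\begin{lem}\label{lem:branch}
Let $a$ be regular and let $\rho$ be as in Theorem \ref{thm:suff}. With the points $a_j$, $j\neq k$, held fixed, $\rho$ is a continuous function of $a_k$ which takes each value at most countably many times.
\end{lem}

\begin{proof}
Let $\hat a$ be the sequence with $t=a_k$ deleted. It is regular, and Definition \ref{def:reg} gives $s(\zeta)=(\zeta-t)^{-1}+\hat s(\zeta)$, where $\hat s$ is associated with $\hat a$. Hence $T=d_kg_k^2+\hat T$. The density of $d_kg_k^2$ is proportional to $u^{-1/2}\e^{-(x-t)u/2}$ on $u>0$. By \eqref{eqn:Kf}, up to a factor independent of $w$, $K(w;a)$ equals
\[
I_w(t)=\int_0^\infty u^{-1/2}\e^{tu/2}\hat K(w-u)\,\dd u,\qquad\hat K=K(\,\cdot\,;\hat a).
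\]
Lemma \ref{lem:density} shows that
\begin{equation}\label{eqn:super}
0<\hat K(u)\leq C_x\e^{xu/2}\qquad\text{for every }x>\hat a_1 .
\end{equation}
So $I_w$ is entire and positive on $\rr$, and $\rho$ is a constant multiple of $I_w/I_{w'}$.

Suppose that $I_w=\kappa I_{w'}$ on an uncountable set, for some $\kappa>0$. Then this holds identically. By uniqueness of the Laplace transform, $\hat K(w-u)=\kappa\hat K(w'-u)$ for all $u\geq0$. Iterating, we get $\hat K(w-l(w-w'))=\kappa^{-l}\hat K(w)$ for all integers $l\geq1$. This contradicts \eqref{eqn:super} when $x$ is large.
\end{proof}

Let $e_k$ denote the $k$th coordinate vector.

\begin{lem}\label{lem:shift}
Under $\pp_0$, the conditional law of $a_k$ given $(a_j)_{j\neq k}$ is absolutely continuous. For each $u\geq0$, the law of $a+ue_1$ is absolutely continuous with respect to $\pp_0$.
\end{lem}

\begin{proof}
We use the Wigner model. Under $P_{N,0}$, the density $h_N$ of $a^N$ on the ordered chamber is proportional to
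\[
Z(1)\prod_{i<j}(\lambda_i-\lambda_j)\prod_j\e^{-N\lambda_j^2/4},
\]
and $Z(1)$ is nondecreasing in each eigenvalue. Let $\tau=\min\{1,(a_{k-1}^N-a_k^N)/2\}$, with $\tau=1$ if $k=1$. For $0\leq u\leq\tau$ and $t=a_k^N+u$,
\begin{align*}
\partial_u\log h_N(a^N+ue_k)&\geq\sum_{j\neq k}\frac1{t-a_j^N}-N^{1/3}-\frac t2N^{-1/3}\\
&\geq s_N(a_1^N+1)-k-\frac k\tau-|a_k^N|-1 .
\end{align*}
The last expression and $1/\tau$ are tight, by Proposition \ref{prop:conv} and Theorem \ref{thm:BV}. Hence, for large $N$, outside an event of probability at most $\epsilon(M)$, where $\epsilon(M)\to0$ as $M\to\infty$, we have
\[
h_N(a^N+ue_k)\geq\e^{-M}h_N(a^N),\qquad0\leq u\leq1/M .
\]
When $k=1$ we may take $0\leq u\leq1$. Changing variables and letting $N\to\infty$, we obtain
\begin{equation}\label{eqn:shift}
\ee_0F(a+ue_k)\leq\e^M\ee_0F(a)+\epsilon(M)
\end{equation}
for continuous functions $0\leq F\leq1$ of finitely many coordinates. By approximation in $L^1$ of the sum of the two laws, it holds for all Borel $0\leq F\leq1$.

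Taking $k=1$ and $M\to\infty$ proves the second claim for $u\leq1$, and iteration gives all $u$. For the first claim, let $S$ be a Borel set whose sections in the $k$th coordinate are Lebesgue null. By \eqref{eqn:shift}, $\pp_0(S)\leq\e^M\pp_0(S+ue_k)+\epsilon(M)$. By Fubini's theorem, $\pp_0(S+ue_k)=0$ for almost every $u$. Thus $\pp_0(S)=0$.
\end{proof}

\noindent{\bf Proof of Theorem \ref{thm:suff}.} The measures $\pp_w$ all have the same null sets, so (i) follows from Lemmas \ref{lem:branch} and \ref{lem:shift}. In particular $\rho$ has no atoms, and neither does $a_1$.

Suppose that the test $\{a_1>t\}$ has level $\alpha\in(0,1)$ and is most powerful. By the Neyman--Pearson lemma, there is a $\kappa$ such that $\{a_1>t\}=\{\rho>\kappa\}$ up to a null set. By Lemma \ref{lem:shift}, almost surely and for all rational $u\geq0$, we have $\rho(a+ue_1)>\kappa$ if and only if $a_1+u>t$. On the event $\{a_1<t\}$, which has positive probability, continuity then gives
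\[
\rho(t,a_2,a_3,\dots)=\kappa .
\]
For fixed $a_3,a_4,\dots$, Lemma \ref{lem:branch} allows only countably many such $a_2$. This contradicts Lemma \ref{lem:shift} with $k=2$. \qed

\section{Estimation of the spike}\label{sec:mmse}

We now consider \eqref{eqn:model} with $\theta=1+wN^{-1/3}$. Let $\Gamma=\ee[vv^T\mid Y]$, and let $\xi_j$ be the unit eigenvectors of $Y$. In the notation of the proof of Lemma \ref{lem:rep}, the posterior law of $\sqrt\theta\,v$ is the law of $X$ conditioned on $|X|^2=\theta$, that is, on $T=w$. This law is invariant under changing the sign of any coordinate in the eigenbasis. Therefore
\begin{equation}\label{eqn:Gamma}
\Gamma=\theta^{-1}N^{-1/3}\sum_jp_j^N\xi_j\xi_j^T,\qquad p_j^N=\ee_g[d_jg_j^2\mid T=w],
\end{equation}
where $\ee_g$ is the expectation over the $g_j$. Since
\[
\ee_g[d_jg_j^2\e^{-\ii uT/2}]=\frac{\Phi(u)}{x+\ii u-a_j^N},
\]
we have $p_j^N=p_j(w;a^N)$. The resulting formula for $\|\Gamma\|_F^2$ is the representation of the squared overlap in \cite{LS}. To take expectations in it we need a tail bound which is uniform in $N$.

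\begin{lem}\label{lem:ui}
Under $P_{N,w}$, the variables $\sum_j(p_j^N)^2$ are bounded in $L^{11/10}$.
\end{lem}

\begin{proof}
We will show that for a large constant $x_0$ and every deterministic $x\in[x_0,N^{1/3}]$,
\begin{equation}\label{eqn:ui}
\pp\Big(\sum_j(p_j^N)^2>Cx^{5/2}\Big)\leq Cx^{-3}.
\end{equation}
For larger $x$ this is trivial, because the sum is at most $\theta^2N^{2/3}$. The lemma follows, as $11/10<6/5$.

We first prove that
\begin{equation}\label{eqn:a1tail}
\pp(a_1^N\geq x)\leq Cx^{-3}.
\end{equation}
A superscript $\circ$ will denote quantities computed from $H$ instead of $Y$. Let $y=x/10$. By Lemma \ref{lem:loop} and Theorem \ref{thm:tails}(i), with probability at least $1-Cx^{-3}$,
\[
a_1^\circ\leq x/100,\qquad|s_N^\circ(\ii y)+\sqrt{\ii y}|\leq\sqrt y/10 .
\]
Fix such an $H$. For $t\leq x/100$ we have $(x-t)^2\geq c(t^2+y^2)$ and
\[
\frac1{x-t}+\frac t{t^2+y^2}=\frac{y^2+tx}{(x-t)(t^2+y^2)}\leq\frac14\,\frac y{t^2+y^2}.
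\]
Summing over $t=a_j^\circ$ gives
\[
\sum_j(d_j^\circ)^2\leq Cx^{-1/2},\qquad s_N^\circ(x)\leq\Re s_N^\circ(\ii y)+\tfrac14|\Im s_N^\circ(\ii y)|\leq-c\sqrt x .
\]
With $z=2+xN^{-2/3}$, the event $a_1^N\geq x$ is the event $\theta v^T(z-H)^{-1}v\geq1$. Writing $v=g/|g|$ in the eigenbasis of $H$, with $g$ standard Gaussian, it becomes
\[
\sum_j\big(d_j^\circ-\theta^{-1}N^{-2/3}\big)g_j^2\geq0 .
\]
This sum has mean $s_N^\circ(x)+w/\theta\leq-c\sqrt x/2$ and fourth central moment at most $C/x$. Markov's inequality gives \eqref{eqn:a1tail}.

We return to $Y$. By \eqref{eqn:a1tail} and Lemma \ref{lem:loop}, with probability at least $1-Cx^{-3}$ we have $a_1^N\leq x/2$ and $|s_N(\ii x)+\sqrt{\ii x}|\leq\sqrt x/10$. On this event $x-a_j^N\asymp|\ii x-a_j^N|$, and so
\begin{equation}\label{eqn:good}
d_j\leq\frac2x,\qquad\sum_jd_j^2\asymp x^{-1/2},\qquad|s_N(x)|\leq|s_N(\ii x)|+Cx\sum_jd_j^2\leq C\sqrt x .
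\end{equation}
By Chebyshev's inequality, $f_x^N$ gives mass at least $1/2$ to a deterministic interval $\mathcal I=[-C_1\sqrt x,C_1\sqrt x]$. For $w'\in\mathcal I$, \eqref{eqn:rep} and \eqref{eqn:taylor} show that
\[
f_x^N(w')\leq\e^{Cx^{3/2}}f_x^N(w)\frac{L_N(w')}{L_N(w)}.
\]
The last ratio has mean $1$ under $P_{N,w}$. Its integral over $w'\in\mathcal I$ is therefore at most $x^4$, except with probability $Cx^{-7/2}$. Outside of these exceptional events we conclude that
\begin{equation}\label{eqn:flow}
f_x^N(w)\geq\e^{-Cx^{3/2}}.
\end{equation}

By \eqref{eqn:good} and concavity of the logarithm, for $x\geq x_0$,
\[
|\Phi(u)|=\prod_j(1+u^2d_j^2)^{-1/4}\leq(1+4u^2/x^2)^{-x^2\sum_jd_j^2/16}\leq(1+4u^2/x^2)^{-1}.
\]
Let $\tilde f$ be the density of $T$ with $g_j$ replaced by $\sqrt2g_j$. This replacement decreases the modulus of the characteristic function, so $\tilde f\leq Cx$. By Jensen's inequality and \eqref{eqn:flow},
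\[
\exp\Big(\frac{p_j^N}{4d_j}\Big)\leq\ee_g[\e^{g_j^2/4}\mid T=w]=\frac{\sqrt2\,\tilde f(w)}{f_x^N(w)}\leq\e^{Cx^{3/2}}.
\]
Thus $p_j^N\leq Cx^{3/2}d_j$ for all $j$, and \eqref{eqn:ui} follows from \eqref{eqn:good}.
\end{proof}

\noindent{\bf Proof of Theorem \ref{thm:mmse}.} Dividing $\Phi(u)$ by $1+\ii ud_j$ amounts to adding to $T$ an independent exponential variable of mean $2d_j$. Hence $p_j/d_j$ is a ratio of densities at $w$, and for regular $a$ it is positive by Lemma \ref{lem:density}. The same observation and the identity
\[
\frac1{\zeta-a_i}-\frac1{\zeta-a_j}=\frac{a_i-a_j}{(\zeta-a_i)(\zeta-a_j)}
\]
show that $p_j^N$ is nonincreasing in $j$.

For any estimator $M$ we have $\ee\|M-vv^T\|_F^2=1-\ee\|\Gamma\|_F^2+\ee\|M-\Gamma\|_F^2$. By \eqref{eqn:Gamma} and the Eckart--Young theorem,
\[
N^{2/3}(1-\mmse_N)=\theta^{-2}\ee\sum_j(p_j^N)^2,\qquad N^{2/3}(1-\mmse_N^{(k)})=\theta^{-2}\ee\sum_{j\leq k}(p_j^N)^2 .
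\]
Use the coupling \eqref{eqn:coupling} with $x=a_1+1$. As in the proof of Theorem \ref{thm:main}, $p_j^N\to p_j(w;a)$ for each $j$. Moreover, with $\Phi_N$ denoting the function \eqref{eqn:Phi} for $a^N$,
\[
p_j^N\leq\frac{d_j^N}{4\pi f_x^N(w)}\int|\Phi_N(u)|\,\dd u ,
\]
and the factor multiplying $d_j^N$ converges. By \eqref{eqn:dconv}, $p^N\to p$ in $\ell^2$ almost surely. Lemma \ref{lem:ui} allows us to take expectations. \qed

\section{Extension to other priors}\label{sec:prior}

We prove Theorem \ref{thm:prior} by a second moment computation normalized by the spherical likelihood, following the idea of \cite{DH1}. Write $P=P_{N,w}$ and $P^\pi=P^\pi_{N,w}$. The expectations under $P$, $P^\pi$ and $P_{N,\emptyset}$ are denoted by $\ee$, $\ee^\pi$ and $\ee_\emptyset$. Let $L=L_N(w)$ and $X=\dd P^\pi/\dd P$. Set
\[
\varepsilon=\delta/10,\qquad q_0=N^{-1/3+\varepsilon},\qquad\GG=\{\lambda_1\leq2+N^{-2/3+\varepsilon}\}\cap\{L\geq1/N\}.
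\]
The event $\GG$ depends only on the eigenvalues, so $P^\pi(\GG)=P(\GG)$. Since $P(L<1/N)\leq1/N$, Theorem \ref{thm:tails}(ii) gives $P(\GG^c)\leq2/N$.

For unit vectors $v,v'$ with inner product $q$, define
\[
J(q)=\ee_\emptyset\Big[\exp\Big(\frac{N\theta}2\big(v^TYv+v'^TYv'\big)-\frac{N\theta^2}2\Big)\frac{\one_\GG}L\Big].
\]
The matrix $vv^T+v'v'^T$ has eigenvalues $1\pm q$ and $0$. By rotation invariance we may replace the sum of the two quadratic forms by $(1+q)Y_{11}+(1-q)Y_{22}$. Thus $J$ is even and convex, and so it is nondecreasing on $[0,1]$.

Let $\nu_\pi$ and $\nu$ be the laws of the inner product of two independent samples from $\pi$ and from the sphere. Let $R$ be the inner product of two independent samples from the posterior for the prior $\pi$, and let $\langle\cdot\rangle_\pi$ denote the posterior average. For bounded $F$, Fubini's theorem gives
\begin{equation}\label{eqn:second}
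\int JF\,\dd\nu_\pi=\ee\big[X^2\langle F(R)\rangle_\pi\one_\GG\big],\qquad\int J\,\dd\nu=P(\GG),\qquad\int J(q)q^2\,\dd\nu\leq\ee\|\Gamma\|_F^2 .
\end{equation}

\begin{lem}\label{lem:Jtail}
For large $N$ we have $\int_{|q|>q_0}J\,\dd\nu_\pi\leq\e^{-cN^{3\varepsilon}}$.
\end{lem}

\begin{proof}
Let $q_0\leq q\leq1$. The exponential in the definition of $J$ shifts the mean of $Y$ to the matrix $\mathrm{diag}(\theta(1+q),\theta(1-q),0,\dots,0)$. As $\theta(1+q)\geq1+q/2$, we get
\begin{equation}\label{eqn:Jb}
J(q)\leq N\e^{N\theta^2q^2/2}\,\pp\Big(\lambda_1\big(H+(1+q/2)e_1e_1^T\big)\leq2+N^{-2/3+\varepsilon}\Big).
\end{equation}
We estimate this probability by a test vector, as in \cite{LR}. By an orthogonal change of basis which fixes $e_1$, $H$ becomes tridiagonal with independent entries \cite{DE}. The diagonal entries are $N(0,2/N)$ and the off-diagonal ones are $\chi_{N-j}/\sqrt N$.

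Let $\mu=(1+q/2)^{-1}$ and $h_j=\sqrt{1-\mu^2}\,\mu^{j-1}$ for $1\leq j\leq N$, so that $|h|\leq1$. Let $\mathcal Q$ be the quadratic form of the spiked tridiagonal matrix at $h$. Using $\ee\chi_{N-j}/\sqrt N\geq1-(j+1)/N$ and $Nq^3\geq N^{3\varepsilon}$, we find
\[
\ee\mathcal Q\geq\mu+\mu^{-1}-\frac C{Nq}\geq2+\frac{q^2}7 .
\]
The variable $\mathcal Q$ is a Lipschitz function of standard Gaussians, with squared Lipschitz constant at most $CN^{-1}\sum_jh_j^4\leq Cq/N$. On the event in \eqref{eqn:Jb} we have $\mathcal Q\leq2+q^2/14$. By Gaussian concentration, this event has probability at most $\e^{-cNq^3}$. Since $|\theta^2-1|\leq CN^{-1/3}\ll q$, it follows that
\[
J(q)\leq\exp\big(Nq^2/2-cN^{3\varepsilon}\big).
\]
The first bound in \eqref{eqn:prior} gives $\int\e^{Nq^2/2}\dd\nu_\pi\leq CN$, which completes the proof.
\end{proof}

\noindent{\bf Proof of Theorem \ref{thm:prior}.} The density of $\nu$ is proportional to $(1-q^2)^{(N-3)/2}$. For $|q|\leq2q_0$ it agrees with the $N(0,1/N)$ density up to a factor $1+\OO(N^{-1/3+4\varepsilon})$. Hence \eqref{eqn:prior} implies
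\[
\nu_\pi(|q|\geq t)\leq(1+CN^{-\delta})\,\nu(|q|\geq t),\qquad0\leq t\leq q_0 .
\]
Let $\bar q=\min\{|q|,q_0\}$. The functions $J(\bar q)$ and $J(\bar q)\bar q^2$ are nonnegative, nondecreasing in $|q|$, and constant beyond $q_0$. Integrating the tail comparison and using Lemma \ref{lem:Jtail}, we obtain
\begin{equation}\label{eqn:compare}
\int J(q)q^l\,\dd\nu_\pi\leq(1+CN^{-\delta})\int J(q)q^l\,\dd\nu+\e^{-cN^{3\varepsilon}},\qquad l=0,2 .
\end{equation}
With $l=0$, this and \eqref{eqn:second} give
\begin{equation}\label{eqn:chi}
\ee[(X-1)^2\one_\GG]=\int J\,\dd\nu_\pi-P(\GG)\leq CN^{-\delta}.
\end{equation}
Since $\GG^c$ has probability at most $2/N$ under both laws, the total variation bound follows.

The estimator $\Gamma$ is equivariant under rotations, so its risk is the same for every unit vector $v$. Therefore $\mmse_N^\pi\leq\mmse_N$. For the other direction, note that $1-\mmse_N^\pi=\ee^\pi\langle R^2\rangle_\pi$. Let $\mathcal H=\GG\cap\{X\geq1-N^{-\delta/4}\}$. By \eqref{eqn:second} and \eqref{eqn:compare} with $l=2$,
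\[
\ee^\pi[\langle R^2\rangle_\pi\one_{\mathcal H}]\leq(1+o(1))\,\ee[X^2\langle R^2\rangle_\pi\one_\GG]\leq(1+o(1))\,\ee\|\Gamma\|_F^2+\OO(N^{-1}).
\]
By \eqref{eqn:chi}, $P^\pi(\mathcal H^c)\leq CN^{-\delta/2}$. Also, since $P^\pi(X<1/N)\leq1/N$, Lemma \ref{lem:Jtail} gives
\[
\ee^\pi\langle\one_{|R|>q_0}\rangle_\pi\leq\frac3N+N\int_{|q|>q_0}J\,\dd\nu_\pi\leq\frac4N .
\]
Consequently,
\[
\ee^\pi[\langle R^2\rangle_\pi\one_{\mathcal H^c}]\leq Cq_0^2N^{-\delta/2}+\frac4N=o(N^{-2/3}).
\]
By Theorem \ref{thm:mmse}, $\ee\|\Gamma\|_F^2=1-\mmse_N=\OO(N^{-2/3})$. Adding the two contributions yields $\mmse_N^\pi\geq\mmse_N-o(N^{-2/3})$. \qed

\end{document}
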